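# Listing the vertices is essentially optimal: linear and semidefinite lifts of correlation polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the correlation polytope, and hence the cut polytope, has extension complexity $2^n/n^{O(1)}$. The best previous lower bound was $1.5^n$, and $2^n$ is the trivial upper bound. More generally, for every $V\subseteq\{0,1\}^n$, the polytope $\operatorname{conv}\{xx^T:x\in V\}$ has extension complexity $|V|/n^{O(1)}$. We also prove that every semidefinite lift of the correlation polytope, with any block structure, uses a cone of dimension $2^{n-o(n)}$. This exponent is again optimal. Finally, we disprove the conjecture that the matrix $(1-a^Tb)^2$ has full nonnegative rank.

## 1. Introduction

For $V\subseteq\{0,1\}^n$ let
$$\operatorname{COR}(V)=\operatorname{conv}\{xx^T:x\in V\}.$$
Linear optimization over this polytope is quadratic optimization over $V$. The *correlation polytope* $\operatorname{COR}(n)=\operatorname{COR}(\{0,1\}^n)$ is linearly isomorphic to the cut polytope of $K_{n+1}$.

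The *extension complexity* $\operatorname{xc}(P)$ of a polytope $P$ is the least number of inequalities in a linear system whose solution set projects onto $P$. A *semidefinite lift* expresses $P$ as a linear image of an affine section of a product $\mathbb S_+^{r_1}\times\dots\times\mathbb S_+^{r_\ell}$ of positive semidefinite cones. Let $\operatorname{sdp}(P)$ be the least value of $\sum_i r_i^2$ over all such lifts. Up to a factor of two, this is the dimension of the cone, that is, the number of scalar variables.

Writing a point as a convex combination of the vertices shows that both quantities are at most $|V|$ for $P=\operatorname{COR}(V)$. We ask whether any formulation does substantially better.

### Previous results

Fiorini, Massar, Pokutta, Tiwary and de Wolf [7] proved $\operatorname{xc}(\operatorname{COR}(n))\ge 2^{\Omega(n)}$. The best known bound was $1.5^n$, due to Kaibel and Weltge [10]. Both proofs use rectangle coverings of the unique disjointness matrix.

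Sergeev [13] recently showed that this partial matrix has covering number $1.5^n n^{O(1)}$ and partition number $O(1.89^n)$. Thus the unique disjointness pattern cannot give the base $2$. Vandaele, Gillis, Glineur and Tuyttens [14] conjectured that its particular completion
$$M_n(a,b)=(1-a^Tb)^2,\qquad a,b\in\{0,1\}^n,$$
has nonnegative rank $2^n$; see also [2].

For semidefinite lifts with $2\times2$ blocks, Fawzi and Parrilo [6] proved a lower bound $\Omega((9/7)^{n/2})$, and they obtained smaller bases for larger fixed block sizes. For unrestricted lifts, Lee, Raghavendra and Steurer [11] proved $2^{\Omega(n^{2/13})}$. A recent preprint [16] announces exponential bounds for semidefinite relaxations of constraint satisfaction problems. I have not had access to its text, and I claim no priority for a semidefinite bound of the unspecified form $2^{\Omega(n)}$. The point of Theorem 2 is the sharp exponent.

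### New results

Throughout, $n\ge2$ and $|V|\ge2$.

**Theorem 1.** *For every $V\subseteq\{0,1\}^n$,*
$$\frac{|V|}{(2n)^{27}}\le \operatorname{xc}(\operatorname{COR}(V))\le |V|.$$
*The lower bound also holds for every polytope $P\supseteq\operatorname{COR}(V)$ whose points all lie within entrywise distance $1/(216n^{10})$ of $\operatorname{COR}(V)$.*

**Theorem 2.** *There is an absolute constant $C$ such that, if $V\subseteq\{0,1\}^n$ and $|V|=n^k$ for a real $k\ge1$, then*
$$n^{k-Ck^{2/3}}\le \operatorname{sdp}(\operatorname{COR}(V))\le n^k.$$
*In particular, $\operatorname{sdp}(\operatorname{COR}(n))\ge 2^{\,n-O(n^{2/3}\log^{1/3}n)}$.*

Hence a semidefinite lift of $\operatorname{COR}(n)$ with a single block needs matrices of order $2^{n/2-o(n)}$. A lift with blocks of order $2^{o(n)}$ needs $2^{n-o(n)}$ blocks. The latter statement covers second-order cone programs, since a second-order cone of dimension $d$ is representable with $O(d)$ blocks of order two.

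Since $V$ is arbitrary, the theorems also apply to other standard polytopes.

| Polytope | $\operatorname{xc}$ | $\operatorname{sdp}$ |
|---|---|---|
| Cuts of $K_n$ | $2^n/n^{O(1)}$ | $2^{n-o(n)}$ |
| Quadratic assignment ($V$ = the $p\times p$ permutation matrices) | $p!/p^{O(1)}$ | $(p!)^{1-o(1)}$ |
| Quadratic spanning tree on $K_p$ | $p^{\,p-O(1)}$ | $p^{\,p-o(p)}$ |
| $k$-cliques of $K_n$ ($k$ fixed, $n\to\infty$) | $n^{k-O(1)}$ | $n^{k-O(k^{2/3})}$ |

For quadratic assignment, the best previous linear bound I know is $2^{\Omega(p)}$; see [1].

Our proofs use inequalities with large random coefficients. The classical matrix $M_n$ would not suffice, because the conjecture of [14] is false.

**Theorem 3.** *There is $\gamma>0$ such that $\operatorname{rank}_+(M_n)\le(2-\gamma)^n$ for all large $n$.*

Both lower bounds push a factorization forward along a random integer linear map. If the factorization is much smaller than $|V|$, the resulting functions on the integer lattice are smooth up to a small error. We show that they are then unable to reproduce the zeros of certain nonnegative quadratics.

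## 2. Preliminaries

We use the factorization theorem of Yannakakis [15] and its conic version [7, 8], in the following form.

**Factorization theorem.** *Suppose $P$ has a semidefinite lift. Let $\mathcal K$ be its cone, with one extra $1\times1$ block for constant terms. There are elements $F(y)\in\mathcal K$ for $y\in P$, and $U_\lambda\in\mathcal K$ for every affine function $\lambda\ge0$ on $P$, such that $\lambda(y)=\langle U_\lambda,F(y)\rangle$. In the linear case, every matrix of such values $\lambda(y)$ has nonnegative rank at most $\operatorname{xc}(P)+1$.*

On $\{0,1\}^n$, every quadratic polynomial in $x$ is an affine function of $xx^T$. So the theorem applies to all quadratics that are nonnegative on $V$.

Write $e(\theta)=e^{2\pi i\theta}$. The following second-moment estimate is in the spirit of the leftover hash lemma.

**Lemma 4.** *Let $j\le n$, and let $A$ be uniform in $\{0,\dots,K-1\}^{m\times j}$. Let $\theta\in[-\frac12,\frac12]^m$ satisfy $\|\theta\|_\infty\ge n/K$. For every map $f$ from $\{0,1\}^j$ to a Euclidean space,*
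$$\mathbb E_A\Big\|\sum_x f(x)e(\theta\cdot Ax)\Big\|^2\le2\sum_x\|f(x)\|^2.$$

*Proof.* Let $\varphi=\mathbb E\,e(\theta\cdot a)$, where $a$ is a column of $A$. Summing a geometric series in the largest coordinate of $\theta$ gives
$$|\varphi|\le \frac1{2K\|\theta\|_\infty}\le\frac1{2n}.$$
The left side of the claimed inequality is the Hermitian form of $\left(\begin{smallmatrix}1&\varphi\\ \bar\varphi&1\end{smallmatrix}\right)^{\otimes j}$ evaluated at $f$. This matrix has norm $(1+|\varphi|)^j\le\sqrt e<2$. ∎

## 3. Linear lifts

Fix
$$K=6n^4,\qquad L=nK,\qquad D=n^2.$$
Norms of functions on $\mathbb Z_L$ and on the cube use counting measure. For $N:\mathbb Z_L\to\mathbb R_{\ge0}$, define its *jump function*
$$JN(t)=\max\{0,\;N(t+1)-2N(t)\}.$$
The map $J$ is subadditive and commutes with translations.

The first lemma says that the jumps of a nonnegative function of low Fourier degree are concentrated on few points.

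**Lemma 5.** *Let $N=G+R$ be nonnegative on $\mathbb Z_L$, where $G$ is real and has Fourier support in $\{-D,\dots,D\}$. Then*
$$\|JN\|_1\le\sqrt{2Dn}\,\|JN\|_2+6\|R\|_1+2^{-n}\|N\|_1.$$

*Proof.* Put $g(t)=G(t+1)-2G(t)$ and $\rho(t)=|R(t+1)-2R(t)|$. A nonzero trigonometric polynomial of degree at most $D$ has at most $2D$ zeros in a period. Hence at most $2D$ points $t$ satisfy $g(t)>0\ge g(t+1)$. Divide $\mathbb Z_L$ into three classes.

(i) If $g(t)\le0$, then $JN(t)\le\rho(t)$.

(ii) Suppose $g$ is positive at all of $t,t+1,\dots,t+n$. At each of these points $s$ we have $N(s)\le\frac12(N(s+1)+\rho(s))$. Since $N\ge0$, iteration gives
$$JN(t)\le N(t+1)\le2^{-n}N(t+n+1)+\sum_{i=1}^n2^{-i}\rho(t+i).$$

(iii) At most $2Dn$ points remain. By Cauchy–Schwarz they contribute at most $\sqrt{2Dn}\,\|JN\|_2$.

Sum the three contributions and use $\|\rho\|_1\le3\|R\|_1$. ∎

For $f:\{0,1\}^j\to\mathbb R_{\ge0}$ and a uniformly random $a\in\{0,\dots,K-1\}^j$, define
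$$N_f(t)=\sum_{x:\ a\cdot x\equiv t\ (\mathrm{mod}\ L)}f(x).$$

**Proposition 6 (jump inequality).** *For every $f:\{0,1\}^n\to\mathbb R_{\ge0}$,*
$$\mathbb E_a\|JN_f\|_2^2\le400n^2\|f\|_2^2.$$

*Proof.* First let $f\ge0$ be a function of $j\le n$ variables. Let $R$ be the part of $N_f$ with frequencies outside $\{-D,\dots,D\}$. Since $D/L=n/K$, Parseval's identity and Lemma 4 give $\mathbb E\|R\|_2^2\le2\|f\|_2^2$. Therefore $\mathbb E\|R\|_1^2\le2L\|f\|_2^2$. Also $2^{-n}\|N_f\|_1\le\|f\|_2$.

Square the inequality of Lemma 5, using $(\alpha+\beta+\delta)^2\le3(\alpha^2+\beta^2+\delta^2)$, and take expectations:
$$\mathbb E\|JN_f\|_1^2\le6n^3\,\mathbb E\|JN_f\|_2^2+(216L+3)\|f\|_2^2.$$
Dividing by $K$,
$$\frac1K\,\mathbb E\|JN_f\|_1^2\le\frac1n\,\mathbb E\|JN_f\|_2^2+217n\|f\|_2^2.\tag{1}$$

Let $c_j$ be the least constant such that $\mathbb E\|JN_f\|_2^2\le c_j\|f\|_2^2$ for all $f\ge0$ in $j$ variables. Then $c_0=1$.

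For $j\ge1$, let $f_0,f_1$ be the restrictions of $f$ to $x_j=0$ and $x_j=1$, and put $s_i=JN_{f_i}$. These functions do not depend on $a_j$. Since $N_f(t)=N_{f_0}(t)+N_{f_1}(t-a_j)$,
$$JN_f(t)\le s_0(t)+s_1(t-a_j).$$
The shift $a_j$ takes each value with probability at most $1/K$. Hence
$$\mathbb E_{a_j}\|JN_f\|_2^2\le\|s_0\|_2^2+\|s_1\|_2^2+\frac2K\|s_0\|_1\|s_1\|_1\le\sum_{i=0}^1\Big(\|s_i\|_2^2+\frac1K\|s_i\|_1^2\Big).$$
Average over $a_1,\dots,a_{j-1}$ and apply (1) to $f_0$ and $f_1$. Since $\|f\|_2^2=\|f_0\|_2^2+\|f_1\|_2^2$, we obtain
$$c_j\le(1+1/n)c_{j-1}+217n.$$
Thus $c_n\le e+217(e-1)n^2\le400n^2$. ∎

**Proof of Theorem 1.** For $a\in\{0,\dots,K-1\}^n$, $b\in\{-1,\dots,L-2\}$ and $x\in V$, put
$$S(a,b;x)=(a\cdot x-b)^2+\tfrac12.$$
This is the value at $Y=xx^T$ of the affine function
$$a^TYa-2b\sum_i a_iY_{ii}+b^2+\tfrac12.$$
The function is at least $\frac12$ on $\operatorname{COR}(V)$, and its coefficient vector has $\ell_1$-norm at most $3L^2$. As $6L^2=216n^{10}$, it is nonnegative on every polytope $P$ allowed in the theorem. By the factorization theorem,
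$$S(a,b;x)=\sum_{i=1}^r g_i(a,b)f_i(x),\qquad g_i,f_i\ge0,\qquad r\le\operatorname{xc}(P)+1.$$
Extend each $f_i$ by zero outside $V$.

Fix $a$. Since $0\le a\cdot x\le L-2$, the congruences $a\cdot x\equiv b$ and $a\cdot x\equiv b+1$ modulo $L$ are equivalent to the corresponding equalities. For a given $x$, each holds for exactly one $b$. The corresponding entries of $S$ are $\frac12$ and $\frac32$. Therefore
$$\frac{|V|}2=\sum_b\Big(\sum_{x\in V:\,a\cdot x=b+1}S(a,b;x)-2\sum_{x\in V:\,a\cdot x=b}S(a,b;x)\Big)\le\sum_i\sum_b g_i(a,b)\,JN_{f_i}(b).$$
Put $\|g_i\|^2=\mathbb E_a\sum_b g_i(a,b)^2$. Averaging over $a$ and applying Cauchy–Schwarz and Proposition 6 gives
$$\frac{|V|}2\le20n\sum_i\|g_i\|\,\|f_i\|_2\le20n\sqrt r\,\Big(\sum_i\|g_i\|^2\|f_i\|_2^2\Big)^{1/2}.$$
The terms $g_if_i$ are nonnegative and $S\le L^2$. So
$$\sum_i\|g_i\|^2\|f_i\|_2^2\le\mathbb E_a\sum_{b,x}S(a,b;x)^2\le L^5|V|.$$
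It follows that
$$r\ge\frac{|V|}{1600n^2L^5}=\frac{|V|}{1600\cdot6^5\,n^{27}}.$$
Finally, $\operatorname{xc}(P)\ge r/2$ and $3200\cdot6^5<2^{27}$. ∎

## 4. Semidefinite lifts

The quadratics of Section 3 are sums of squares, so they cannot give a semidefinite lower bound. We replace them by quadratics that are nonnegative only on a lattice and are determined, up to scale, by their lattice zeros.

In this section $\|\cdot\|$ denotes the Frobenius norm of a matrix, and all implied constants are absolute.

### 4.1 Many rigid quadratics

Let $\mathcal T=\{t\in\mathbb Z_{\ge0}^m:\|t\|_1\le2\}$. Every function on $\mathcal T$ extends uniquely to a polynomial of degree at most two.

**Lemma 7.** *There is an absolute constant $c$ with the following property. Let $d\ge8$ be divisible by $4$, let $m=d+1$, let $B\ge m$ be an integer, and put $W=B^c$. There is a family $\mathcal Q$ of at least $B^{d^2/4}$ distinct quadratic polynomials $Q:\mathbb Z^m\to\mathbb Z_{\ge0}$, each satisfying:*

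*(a) $Q(0)=1$, and $Q(t)\le W(1+\|t\|_\infty)^2$ for all $t$.*

*(b) If $p$ is a real polynomial of degree at most two and $|p|\le\delta$ on*
$$\mathcal Z(Q)=\{t\in\mathbb Z^m:Q(t)=0,\ \|t\|_1\le W\},$$
*then $|p(t)-Q(t)p(0)|\le W\delta$ for all $t\in\mathcal T$.*

*Proof.* The basic configuration is Dutour's perfect Delaunay polytope [4]; see also [5]. We verify all the properties we need.

*One nonnegative quadratic.* Let $\mathsf D_d$ be the lattice of vectors in $\mathbb Z^d$ with even coordinate sum, and let $\mathbf 1$ be the all-ones vector. Define
$$\Lambda=\Big\{(z,h):h\in\mathbb Z,\ z\in\tfrac{1-h}2\mathbf 1+he_1+\mathsf D_d\Big\},\qquad \Omega(z,h)=|z|^2+\Big(\frac d4-1\Big)h^2-\frac d4.$$
If $h$ is even, then every $z_i$ lies in $\mathbb Z+\frac12$, and
$$\Omega=\sum_i\big(z_i^2-\tfrac14\big)+\big(\tfrac d4-1\big)h^2.$$
If $h$ is odd, then $z$ is an integer vector with odd sum, and
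$$\Omega=(|z|^2-1)+\big(\tfrac d4-1\big)(h^2-1).$$
In both cases $\Omega$ is a nonnegative even integer. Its zeros in $\Lambda$ include:

- the points $(z,0)$, where $z\in\{\pm\frac12\}^d$ has an even number of minus signs;
- the points $(\pm e_i,\pm1)$, with independent signs.

*Rigidity.* Suppose that
$$\tilde p=\sum_i\alpha_iz_i^2+\sum_{i<j}\alpha_{ij}z_iz_j+\sum_i\beta_iz_i+h\sum_i\beta_i'z_i+\gamma_0+\gamma_1h+\gamma_2h^2$$
has absolute value at most $\delta$ at these zeros. Since $d>4$, the functions $1$, $2z_i$ and $4z_iz_j$ are orthonormal under the uniform measure on the first set. Thus
$$|\alpha_{ij}|\le4\delta,\qquad|\beta_i|\le2\delta,\qquad\Big|\gamma_0+\tfrac14\sum_i\alpha_i\Big|\le\delta.$$
Signed averages over the four points $(\pm e_i,\pm1)$ give
$$|\beta_i'|\le\delta,\qquad|\gamma_1|\le\delta,\qquad|\alpha_i+\gamma_0+\gamma_2|\le\delta.$$
Put $\lambda=-\gamma_0-\gamma_2$. Then $|\alpha_i-\lambda|\le\delta$, and
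$$|\gamma_2-\lambda(d/4-1)|=|\gamma_0+\lambda d/4|\le(1+d/4)\delta.$$
So every coefficient of $\tilde p-\lambda\Omega$ has absolute value at most $d\delta$.

*Many copies.* Define an affine bijection $\iota:\mathbb Z^m\to\Lambda$ by
$$\iota(t)=\big(\tfrac12\mathbf 1-2e_1,0\big)+t_1(2e_1,0)+\sum_{i=2}^dt_i(e_i-e_1,0)+t_m\big(e_1-\tfrac12\mathbf 1,1\big).$$
Both $\iota$ and its inverse have coefficients $O(m)$, and $\Omega(\iota(0))=2$.

Write $t=(t',t'')\in\mathbb Z^{d/2}\times\mathbb Z^{d/2+1}$. For $X\in\{0,\dots,B-1\}^{(d/2)\times(d/2+1)}$, put
$$\psi_X(t)=\iota(t'+Xt'',t''),\qquad Q_X=\tfrac12\,\Omega\circ\psi_X.$$
If $Q_X=Q_{X'}$, then $Q_0(t'+j(X-X')t'',t'')$ is independent of $j\in\mathbb Z$. The quadratic part of $Q_0$ is positive definite, so $X=X'$. Thus the polynomials $Q_X$ are distinct.

The maps $\psi_X$ and $\psi_X^{-1}$ have coefficients $B^{O(1)}$. For $c$ large enough, this gives (a) and shows that the preimages of the listed zeros lie in $\mathcal Z(Q_X)$.

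For (b), apply rigidity to $\tilde p=p\circ\psi_X^{-1}$. We get $|p(t)-2\lambda Q_X(t)|\le B^{O(1)}\delta$ on $\mathcal T$. At $t=0$ this reads $|p(0)-2\lambda|\le B^{O(1)}\delta$. Since $Q_X\le B^{O(1)}$ on $\mathcal T$, the two bounds give (b). ∎

### 4.2 Counting approximate joint eigenvalues

The next lemma is a matrix form of the decoding argument for quantum random access codes; compare [12]. The matrices need not commute.

**Lemma 8.** *Let $X_1,\dots,X_l$ be real symmetric $r\times r$ matrices. There are at most $4r$ vectors $\lambda\in\mathbb Z^l$ for which some nonzero matrix $v$ satisfies*
$$\|(X_j-\lambda_jI)v\|\le\frac{\|v\|}{4l}\qquad(j=1,\dots,l).$$

*Proof.* Let $P_{j,z}$ be the spectral projector of $X_j$ for the interval $[z-\frac12,z+\frac12)$. Put $\Pi_\lambda=P_{l,\lambda_l}\cdots P_{1,\lambda_1}$. Summing successively over $\lambda_l,\dots,\lambda_1$ gives $\sum_\lambda\Pi_\lambda^T\Pi_\lambda=I$. Hence $\sum_\lambda\|\Pi_\lambda\|^2=r$.

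If $\lambda$ and $v$ satisfy the hypothesis, then $\|(I-P_{j,\lambda_j})v\|\le\|v\|/(2l)$. By telescoping, $\|v-\Pi_\lambda v\|\le\|v\|/2$. Thus $\Pi_\lambda$ has operator norm at least $\frac12$, and so $\|\Pi_\lambda\|^2\ge\frac14$. ∎

### 4.3 Proof of Theorem 2

Set
$$d=8\lceil k^{1/3}\rceil,\quad m=d+1,\quad B=n^m,\quad K=B^{c'},\quad\varepsilon=\Big(\frac{2\pi n}K\Big)^3\Big(\frac{2n}K\Big)^m,$$
where $c'$ is a large absolute integer, fixed in Step 4. Take $\mathcal Q$ and $W$ from Lemma 7. Then
$$|\mathcal Q|\ge n^{d^3/4}>4|V|.\tag{2}$$

Given a lift, the factorization theorem provides block-diagonal positive semidefinite matrices with
$$q(x)=\langle U_q,F(x)\rangle\qquad(x\in V)$$
for every quadratic $q\ge0$ on $V$. Let $r_i$ be the block orders, including the extra block, and put $s=\sum_i r_i^2$. We assume
$$s\le\varepsilon^2|V|/128\tag{3}$$
and derive a contradiction. This proves the theorem, because
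$$\varepsilon\ge K^{-m-3}=n^{-O(m^2)}=n^{-O(k^{2/3})}.$$
Expectations over $x$ are uniform on $V$.

**Step 1: rescaling.** We use an $L^2$ variant of the rescaling of Briët, Dadush and Pokutta [3]. Compress block $i$ to the span of the ranges of the matrices $F_i(x)$, discarding zero blocks. This does not increase $s$, and now $\mathbb E F_i\succ0$.

Choose $w_i:V\to\mathbb R_{\ge0}$ to maximize $\det\mathbb E[w_iF_i]$ subject to $\mathbb E w_i^2\le1$. Apply a congruence to all $F_i(x)$, and the inverse congruence to all $U_{q,i}$, so that $\mathbb E[w_iF_i]=I$.

First-order optimality gives $\mathbb E[w\operatorname{Tr}F_i]\le r_i$ for every admissible $w$. Taking $w$ proportional to $\operatorname{Tr}F_i$ yields $\mathbb E(\operatorname{Tr}F_i)^2\le r_i^2$. Moreover,
$$(\operatorname{Tr}U_{q,i})^2=\big(\mathbb E[w_i\langle U_{q,i},F_i\rangle]\big)^2\le\mathbb E\langle U_{q,i},F_i\rangle^2.$$
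The numbers $\langle U_{q,i},F_i(x)\rangle$ are nonnegative and sum to $q(x)$. Summing over the blocks, we obtain
$$\mathbb E\|F(x)\|^2\le s,\qquad\sum_i(\operatorname{Tr}U_{q,i})^2\le(\max_Vq)^2.\tag{4}$$

**Step 2: a smooth image.** For $A\in\{0,\dots,K-1\}^{m\times n}$, put
$$N(t)=\mathbb E_x\big[F(x)\mathbf 1_{Ax=t}\big]\succeq0,\qquad\Phi(\theta)=\mathbb E_x\big[F(x)e(\theta\cdot Ax)\big].$$
Then $N(t)=\int_{[-1/2,1/2]^m}\Phi(\theta)e(-\theta\cdot t)\,d\theta$ for $t\in\mathbb Z^m$.

Call $\theta$ *low* if $\|\theta\|_\infty<n/K$, and *high* otherwise. By Lemma 4, (4) and (3), we can fix $A$ such that
$$\int_{\rm high}\|\Phi\|^2\le\frac{2s}{|V|}\le\frac{\varepsilon^2}{64}.$$
Put $\eta_i=8\int_{\rm high}\|\Phi_i\|$. By Cauchy–Schwarz, $\sum_i\eta_i^2\le\varepsilon^2$.

Let $\Delta_j$ be the forward difference in coordinate $j$. A third difference $\Delta_{j_1}\Delta_{j_2}\Delta_{j_3}$ multiplies the Fourier integrand by $\mu(\theta)=\prod_{l=1}^3(e(-\theta_{j_l})-1)$. This multiplier satisfies $|\mu(\theta)|\le\min\{8,(2\pi\|\theta\|_\infty)^3\}$.

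The low frequencies contribute $\mathbb E_x[\kappa(Ax-t)F(x)]$, where
$$\kappa(y)=\int_{\rm low}\mu(\theta)e(\theta\cdot y)\,d\theta$$
is real and satisfies $|\kappa|\le\varepsilon$. The high frequencies contribute a real symmetric block-diagonal matrix whose $i$th block has norm at most $\eta_i$. Define
$$\Gamma=\varepsilon\,\mathbb EF+\bigoplus_i\eta_iI\succ0.$$
Then, for every $t$ and every choice of directions,
$$-\Gamma\preceq\Delta_{j_1}\Delta_{j_2}\Delta_{j_3}N(t)\preceq\Gamma.\tag{5}$$
By (4) and Cauchy–Schwarz, we also have
$$\langle\Gamma,U_q\rangle\le2\varepsilon\max_Vq.\tag{6}$$

There are at most $(nK)^m$ values of $Ax$. Choose one, $t_*$, with $\nu:=\Pr_x[Ax=t_*]\ge(nK)^{-m}$. Put
$$\tilde N(t)=\Gamma^{-1/2}N(t_*+t)\Gamma^{-1/2}\succeq0.$$
Let $T$ be the matrix polynomial of degree at most two that agrees with $\tilde N$ on $\mathcal T$. The differences of $\tilde N-T$ of orders $0,1,2$ vanish at the origin. By (5), its third differences have operator norm at most $1$. Summing three times along shortest lattice paths gives
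$$\|\tilde N(t)-T(t)\|_{\rm op}\le\|t\|_1^3\qquad(t\in\mathbb Z^m).\tag{7}$$

**Step 3: using the zeros.** Fix $Q\in\mathcal Q$. The function $q(x)=Q(Ax-t_*)$ is a quadratic that is nonnegative on $V$. Put $u=\nu^{-1/2}\Gamma^{1/2}U_q^{1/2}$. By (6) and Lemma 7(a),
$$\|u\|^2\le2\varepsilon W(nK)^{m+2}=\frac{2W(2\pi)^3n^5(2n^2)^m}K\le\frac{B^{O(1)}}K.\tag{8}$$
The implied constant does not depend on $c'$. The gain $1/K$ arises because third differences contribute $K^{-3}$, whereas $q$ grows only like $K^2$.

The factorization gives
$$\operatorname{Tr}\big(u^T\tilde N(t)u\big)=Q(t)\,\frac{\Pr_x[Ax=t_*+t]}\nu.$$
This equals $1$ at $t=0$ and vanishes on $\mathcal Z(Q)$. Since $\tilde N(t)\succeq0$, it follows that $\tilde N(t)u=0$ on $\mathcal Z(Q)$. By (7), $\|T(t)u\|\le W^3\|u\|$ there.

Apply Lemma 7(b) to $p(t)=\langle Y,T(t)u\rangle$ for every matrix $Y$ with $\|Y\|=1$. Since $T=\tilde N$ on $\mathcal T$, we obtain
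$$\|(\tilde N(t)-Q(t)\tilde N(0))u\|\le W^4\|u\|\qquad(t\in\mathcal T).\tag{9}$$

**Step 4: too many eigenvalues.** Define
$$H=I+\tilde N(0),\qquad X_t=H^{-1/2}\tilde N(t)H^{-1/2}\quad(t\in\mathcal T).$$
These symmetric matrices do not depend on $Q$. Their order is at most $s\le|V|$.

For $Q$ and $u$ as in Step 3, put $v=H^{1/2}u$. Then $\|v\|^2=\|u\|^2+1\ge1$, and
$$(X_t-Q(t)I)v=H^{-1/2}\big(\tilde N(t)u-Q(t)\tilde N(0)u-Q(t)u\big).$$
We have $H\succeq I$, and $Q\le9W$ on $\mathcal T$. So (8) and (9) give
$$\|(X_t-Q(t)I)v\|\le(W^4+9W)\|u\|\le B^{O(1)}K^{-1/2}.$$
Since $|\mathcal T|\le B^2$, a sufficiently large absolute $c'$ makes this at most $1/(4|\mathcal T|)$.

The vectors $(Q(t))_{t\in\mathcal T}$ are integral, and they are distinct for distinct $Q$. Lemma 8 now gives $|\mathcal Q|\le4|V|$, contradicting (2). ∎

## 5. The matrix $M_n$ does not have full nonnegative rank

The proof of Theorem 3 combines Sergeev's use of Hamming codes [13] with Hrubeš's use of search protocols to construct nonnegative factorizations [9].

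Identify $a$ and $b$ with subsets of $[n]$ held by two players. A deterministic protocol partitions the matrix into one rectangle per transcript. Nonnegative rank is subadditive over such a partition, and submultiplicative under entrywise products.

**Reduction to a balanced case.** Fix a large integer $\ell$. The players first announce $|a|$ and $|b|$. If $n-|a|-|b|>n/\ell^2$, one of the sets has size below $(\frac12-\frac1{2\ell^2})n$. The resulting submatrix then has at most $2^{(1-\delta)n}$ rows or at most that many columns, where $\delta=\delta(\ell)>0$.

Otherwise, split $[n]$ into $\lceil n/\ell\rceil$ blocks $I$ of size at most $\ell$. The players announce all the numbers $|a\cap I|$ and $|b\cap I|$. Put $z_I=|I|-|a\cap I|-|b\cap I|$.

- If some $z_I<0$, they reveal both sets on that block and find a common element.
- If all $z_I\ge0$, at most $n/\ell^2$ blocks have $z_I>0$. They reveal both sets on all these blocks.

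This produces $2^{O(n\log \ell/\ell)}$ rectangles, which is at most $2^{n/2}$ when $\ell$ is large. It suffices to show that each has nonnegative rank $n^{O(1)}$.

If a common element $i$ is known, the entry is $(\sum_{j\ne i}a_jb_j)^2$. This has nonnegative rank at most $n^2$.

On every other rectangle, the union $X$ of the blocks with $z_I=0$ satisfies $a\cap b\subseteq X$ and $|a\cap X|+|b\cap X|=|X|$. Put $E=\{j\in X:a_j=b_j\}$. Then $|E|=2|a\cap b|$, so the entry is $(|E|-2)^2/4$.

**The balanced case.** We use two observations.

1. For any $S\subseteq X$, two bits of communication determine the parity of $|E\cap S|$. If it is odd, bisection finds an element of $E\cap S$ with $O(\log n)$ bits.
2. On a rectangle where a subset $E'\subseteq E$ is known, the matrix
$$|E|-|E'|=\sum_{j\in X\setminus E'}\mathbf 1_{a_j=b_j}$$
has nonnegative rank at most $2n$.

Fix $O(\log n)$ test sets such that every subset of $X$ of size $1$, $2$ or $3$ meets some test set in an odd number of elements. The set $X$, together with its subsets defined by the binary digits of the indices, has this property. The players compute the parity of $E$ on every test set.

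If some parity is odd, they find an element of $E$. Since $|E|$ is even, they can then find a second. By observation 2, $(|E|-2)^2$ has nonnegative rank at most $4n^2$ on each resulting rectangle.

If all the parities are even, use the identity
$$(|E|-2)^2=4+\sum_{i\in X}\mathbf 1_{a_i=b_i}\,(|E|-4).$$
Fix $i$ and one of the two subrectangles on which $a_i=b_i$. Start from the known set $E'=\{i\}$. As long as $|E'|\le3$, some test set has odd intersection with $E'$, and hence with $E\setminus E'$. So the players can find another element of $E$.

After $O(\log n)$ bits they know four elements of $E$, and observation 2 applies to $|E|-4$. Every summand therefore has nonnegative rank $n^{O(1)}$. This proves Theorem 3. ∎

## 6. What remains open

We have not optimized the exponent $27$ in Theorem 1, and we do not decide whether $\operatorname{xc}(\operatorname{COR}(n))$ equals $2^n$ exactly. Theorem 2 determines the exponent of the dimension of a semidefinite lift. For the order of a single matrix block, it leaves a gap between $2^{n/2-o(n)}$ and $2^n$.

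## References

1. P. Aurora, H. R. Tiwary. On the complexity of some facet-defining inequalities of the QAP-polytope. arXiv:2010.06401.
2. T. Baeckelant, A. Vandaele, N. Gillis. Computing lower bounds on the nonnegative rank via non-convex optimization solvers. arXiv:2605.14058.
3. J. Briët, D. Dadush, S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. *Math. Program.* 153 (2015).
4. M. Dutour. Infinite serie of extreme Delaunay polytopes. *European J. Combin.* 26 (2005).
5. M. Dutour, R. Erdahl, K. Rybnikov. Perfect Delaunay polytopes in low dimensions. *Integers* 7 (2007), A39.
6. H. Fawzi, P. A. Parrilo. Exponential lower bounds on fixed-size psd rank and semidefinite extension complexity. arXiv:1311.2571.
7. S. Fiorini, S. Massar, S. Pokutta, H. R. Tiwary, R. de Wolf. Exponential lower bounds for polytopes in combinatorial optimization. *J. ACM* 62 (2015).
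8. J. Gouveia, P. A. Parrilo, R. R. Thomas. Lifts of convex sets and cone factorizations. *Math. Oper. Res.* 38 (2013).
9. P. Hrubeš. On the nonnegative rank of distance matrices. *Inform. Process. Lett.* 112 (2012).
10. V. Kaibel, S. Weltge. A short proof that the extension complexity of the correlation polytope grows exponentially. *Discrete Comput. Geom.* 53 (2015).
11. J. R. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.
12. A. Nayak. Optimal lower bounds for quantum automata and random access codes. FOCS 1999.
13. I. S. Sergeev. Upper bounds for the monotone rank of the unique disjointness matrix. arXiv:2607.27014.
14. A. Vandaele, N. Gillis, F. Glineur, D. Tuyttens. Heuristics for exact nonnegative matrix factorization. arXiv:1411.7245, §6.4.
15. M. Yannakakis. Expressing combinatorial optimization problems by linear programs. *J. Comput. System Sci.* 43 (1991).
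16. *Exponential lower bounds on semidefinite programming relaxations for CSPs.* Preprint, arXiv:2612.02300.
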